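\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\newcommand\Q{{\mathbb Q}}
\newcommand\Fp{{\mathbb F}_p}
\newcommand\Ker{{\mathsf{Ker}}}
\newcommand\Rist{{\mathsf{Rist}}}
\newcommand\rk{{\mathsf{rk}}}
\newcommand\A{{\mathcal A}}
\newcommand\Lat{{\mathcal L}}
\newcommand\dimh{{\dim_{\mathcal H}}}

\begin{document}

\title{Branch quotients of Golod--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Golod--Shafarevich group, abstract or pro-$p$, has
uncountably many quotients that are just infinite branch groups of
$p$-adic automorphisms of the $p$-ary rooted tree. In the abstract
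case the quotients are finitely generated $p$-groups. It follows that
branch groups occur as Galois groups of everywhere unramified
extensions of number fields and, over every number field, as Galois
groups of tame extensions ramified at finitely many primes. This
confirms the existence part of a prediction of Boston. We also show
that positive Hausdorff dimension cannot be added to the conclusion:
every Golod--Shafarevich pro-$p$ group has a Golod--Shafarevich
quotient all of whose spherically transitive actions on the $p$-ary
tree have dimension 0.
\end{abstract}

\maketitle


\section{Introduction}

There are two classical sources of finitely generated, residually
finite, infinite $p$-groups. The older one is the inequality with
which Golod and Shafarevich solved the class field tower
problem~\cite{golod-s}. The other one consists of groups acting on
rooted trees. It begins with the examples of
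Grigorchuk~\cite{grigorchuk:burnside} and Gupta and
Sidki~\cite{gupta-s} and leads to the class of branch groups, one of
the classes into which just infinite groups
split~\cite{grigorchuk:jibg,wilson:ji}. Branch groups are usually
produced by writing down their generators. In this way
\v Suni\'c~\cite{sunic} obtained, for every prime $p$, finitely
generated branch groups of $p$-adic automorphisms whose closures have
Hausdorff dimension arbitrarily close to 1, and
Siegenthaler~\cite{siegenthaler} reached dimension 1.

Part of the interest in such groups comes from number theory. Let
$G_{K,S}$ be the Galois group of the maximal pro-$p$ extension of a
number field $K$ that is unramified outside a finite set $S$ of
primes, none of which lies over $p$. This group is often infinite, by
the Golod--Shafarevich inequality, while the Fontaine--Mazur
conjecture says that all of its $p$-adic linear representations have
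finite image. Boston proposed to use actions on rooted trees instead.
He predicted that the just infinite quotients of $G_{K,S}$ are branch
groups and that they admit actions of positive Hausdorff dimension
(see~\cite{boston:horizons,boston:tame}, and the accounts
in~\cite{aitken-h-m,farina}). Ershov and
Jaikin-Zapirain~\cite{ershov-j} constructed hereditarily just
infinite quotients of Golod--Shafarevich groups, so one cannot expect
all just infinite quotients to be branch. This leaves the question
whether any of them is. Iteration of postcritically finite
polynomials gives finitely ramified extensions with large groups of
tree automorphisms, but the known examples are wildly ramified. As
far as we know, no group $G_{K,S}$ has been shown to have a branch
quotient.

The main purpose of this article is to show that the
Golod--Shafarevich inequality alone forces branching. Every
Golod--Shafarevich pro-$p$ group maps onto a just infinite branch
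group of $p$-adic automorphisms, and every abstract
Golod--Shafarevich group maps onto a just infinite branch $p$-group
(Theorem~\ref{branch} and Corollary~\ref{abstract}). Thus each
Golod--Shafarevich group has a quotient that is a Burnside group of
the second kind. In particular, the 2-class field tower of
$\Q(\sqrt{-30030})$ contains uncountably many Galois extensions whose
group is a just infinite branch group on the binary tree, and every
number field has finitely and tamely ramified extensions of this type
for every $p$ (Theorem~\ref{galois}).

The closest earlier work is that of Ershov~\cite{ershov:quotients}
and Ershov and Jaikin-Zapirain~\cite{ershov-j}. We take from there
the weighted rank, the weighted index, the weighted Schreier formula,
and the idea that an open subgroup of large weighted index can absorb
many more relations than the whole group. We combine these in a
weighted version of Lackenby's rank gradient~\cite{lackenby}, which
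is used much as the ordinary one is used in~\cite{osin,schlage}. The
new step is Proposition~\ref{split}, in which relations are imposed on
an open subgroup in such a way that the resulting quotient becomes
independent of its conjugates. The step can be repeated indefinitely,
and each repetition creates one level of the tree.

The prediction on Hausdorff dimension behaves differently. Infinite
finitely constrained groups of $p$-adic automorphisms have positive
dimension~\cite{sunic}, but a branch action of a just infinite group
can have dimension 0~\cite{farina}. We show that every
Golod--Shafarevich pro-$p$ group has a Golod--Shafarevich quotient
without any spherically transitive action of positive dimension
(Theorem~\ref{dimension}). Therefore the quotients in
Theorem~\ref{branch} cannot be required to have positive dimension or
to be finitely constrained. We do not decide whether the groups
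$G_{K,S}$ themselves have actions of positive dimension.


\section{Branch groups}

We recall the definitions, mostly in the notation of~\cite{sunic}.

Let $p$ be a prime and $X=\{0,\dots,p-1\}$. The words over $X$ are the
vertices of the $p$-ary rooted tree $X^*$, and $X^n$ is its level $n$.
Let $C_p$ be the group generated by the cycle $(0\ 1\ \dots\ p-1)$.
The pro-$p$ group $\A(p)$ of $p$-adic automorphisms of $X^*$ is the
infinitely iterated wreath product of copies of $C_p$. We have
$\A(p)=C_p \ltimes \A(p)^X$, and $g=\pi_g\,(g_0,\dots,g_{p-1})$ acts
by
\begin{equation}\label{action}
 g(xv)=\pi_g(x)\,g_x(v), \qquad x \in X,\ v \in X^*.
\end{equation}
Denote by $W_n$ the finite group induced by $\A(p)$ on $X^n$. Its
order is $p^{(p^n-1)/(p-1)}$.

For $P \leq \A(p)$, the stabilizer of level $n$ is denoted by $P_n$.
The rigid stabilizer of a vertex $u$ consists of the elements of $P$
that fix all vertices outside $uX^*$, and $\Rist_P(n)$ is the product
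of the rigid stabilizers of the vertices in $X^n$. The group $P$ is
spherically transitive if it is transitive on every level.

\begin{definition}
A group $P \leq \A(p)$ is a branch group if it is spherically
transitive and $\Rist_P(n)$ has finite index in $P$ for all $n$.
\end{definition}

An infinite group is just infinite if all of its nontrivial normal
subgroups have finite index (for pro-$p$ groups only closed subgroups
are considered). By a $p$-group we mean a group in which the order of
every element is a power of $p$.

\begin{lemma}\label{ji}
Let $P \leq \A(p)$ be a finitely generated branch $p$-group. Then $P$
is just infinite, and its closure $\overline P$ is a just infinite
branch pro-$p$ group.
\end{lemma}
\begin{proof}
In a spherically transitive group, every nontrivial normal subgroup
contains the commutator subgroup of some rigid level stabilizer (see
the proof of Theorem~4 in~\cite{grigorchuk:jibg}). The group
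$\Rist_P(n)$ is finitely generated and torsion, so $\Rist_P(n)'$ has
finite index in $P$. Thus $P$ is just infinite. The closed subgroup
$\Rist_{\overline P}(n)$ contains $\Rist_P(n)$, so $\overline P$ is
branch. A nontrivial closed normal subgroup of $\overline P$ contains
the closure of some $\Rist_P(n)'$, which has finite index.
\end{proof}

Our branch groups will be assembled one level at a time.

\begin{lemma}\label{recursion}
Let $Q^{(0)},Q^{(1)},\dots$ be groups and let
\[ \psi_k: Q^{(k)} \to C_p \ltimes (Q^{(k+1)})^X, \qquad
   \psi_k(g)=\pi_g\,(g_0,\dots,g_{p-1}), \]
be homomorphisms with images of finite index. Assume that the kernel
$L^{(k)}$ of $g \mapsto \pi_g$ has index $p$ and that
$g \mapsto g_0$ maps $L^{(k)}$ onto $Q^{(k+1)}$. Then~\eqref{action}
defines homomorphisms $Q^{(k)} \to \A(p)$, and the image of $Q^{(0)}$
is a branch group.
\end{lemma}
\begin{proof}
Formula~\eqref{action} defines the actions of all $Q^{(k)}$ on $X^n$
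simultaneously, by induction on $n$. Let $P^{(k)}$ be the image of
$Q^{(k)}$ in $\A(p)$. It is transitive on $X$, and its first level
stabilizer acts on $0X^*$ as $P^{(k+1)}$. By induction on the level,
all $P^{(k)}$ are spherically transitive.

Since $P^{(k)}$ has finite index in $C_p \ltimes (P^{(k+1)})^X$ for
all $k$, the group $P^{(0)}$ has finite index in
$W_n \ltimes (P^{(n)})^{X^n}$. It therefore meets each of the $p^n$
factors $P^{(n)}$ in a subgroup of finite index. The product of these
intersections has finite index in $P^{(0)}$ and lies in
$\Rist_{P^{(0)}}(n)$.
\end{proof}


\section{Golod--Shafarevich groups}

Let $F$ be the free pro-$p$ group on $x_1,\dots,x_d$. Its completed
group algebra over $\Fp$ is the algebra
$\Lambda=\Fp\langle\!\langle u_1,\dots,u_d\rangle\!\rangle$ of
noncommutative power series in $u_i=x_i-1$. Let $I$ be the
augmentation ideal. The Zassenhaus filtration of $F$ is given by
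$D_n=\{g \in F \mid g-1 \in I^n\}$, and the degree of $g \neq 1$ is
the largest $n$ with $g \in D_n$.

\begin{definition}
A pro-$p$ group is a Golod--Shafarevich group if it is the quotient of
some $F$ by the closed normal subgroup generated by a finite or
countable set $R \subseteq F-\{1\}$ such that, for some $t \in (0,1)$,
\begin{equation}\label{gs}
 dt-1-\sum_{r \in R} t^{\deg r} > 0.
\end{equation}
A finitely generated abstract group is a Golod--Shafarevich group
(for the prime $p$) if its pro-$p$ completion is.
\end{definition}

We list the examples that will be needed. Many others can be found in
the survey~\cite{ershov:survey}.

\begin{example}[Few relations]\label{few}
A pro-$p$ group with a minimal presentation on $d \geq 3$ generators
and fewer than $d^2/4$ relators is a Golod--Shafarevich group. The
relators have degree at least 2, and~\eqref{gs} holds for $t=2/d$.
\end{example}

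\begin{example}[Tame Galois groups]\label{tame}
Let $K$ be a number field with $u$ infinite places and let $S$ be a
finite, possibly empty, set of finite primes of $K$ whose norms are
congruent to 1 modulo $p$. By a theorem of Shafarevich
(see~\cite[Chapter~11]{koch}), the numbers $d$ and $r$ of generators
and relators in a minimal presentation of $G_{K,S}$ satisfy
\[ d \geq |S|-u, \qquad r \leq d+u. \]
By Example~\ref{few}, $G_{K,S}$ is a Golod--Shafarevich group whenever
$d>2+2\sqrt{u+1}$. For $S=\emptyset$, the number $d$ is the $p$-rank
of the class group of $K$.
\end{example}


\section{Elementary properties of the weighted gradient}

A number $t \in (0,1)$ is fixed in this section and the next one. The
computations in this section go back
to~\cite{ershov:quotients,ershov-j}. We include proofs of the forms
that we use.

A \emph{filtered group} is a group $A$ together with a chain
$A=D_1 \geq D_2 \geq \cdots$ of subgroups of finite index, with
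trivial intersection, such that $[D_i,D_j] \leq D_{i+j}$ and
$g^p \in D_{pi}$ for $g \in D_i$. The subgroups $D_n$ are normal and
define a topology on $A$, and $D_n/D_{n+1}$ is an $\Fp$-space of
finite dimension $c_n(A)$. A subgroup $V$ is filtered by the subgroups
$V \cap D_n$, and the quotient by a closed normal subgroup is filtered
by the images of the $D_n$. The free pro-$p$ group $F$ is always given
its Zassenhaus filtration.

The degree of an element is defined as in $F$. The \emph{weight} of
$g$ is $w(g)=t^{\deg g}$, with $w(1)=0$, and the weight $w(Y)$ of a
finite or countable set $Y$ is the sum of the weights of its elements.
Every element of a quotient has a lift of the same weight. The
\emph{weighted rank} $\rk(A)$ is the infimum of the weights of the
sets that generate a dense subgroup of $A$.

The \emph{weighted index} of an open subgroup $V \leq A$ is the finite
product
\[
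 [A:V]_t=\prod_{n \geq 1} \beta_n^{\,c_n(A)-c_n(V)}, \qquad
 \text{where } \beta_n=1+t^n+\dots+t^{(p-1)n}.
\]
It is multiplicative in chains of subgroups. Since
$p^{c_n(A)-c_n(V)}=[VD_n:VD_{n+1}]$, it is at least 1, and it does not
change when we factor out a closed normal subgroup of $A$ contained in
$V$. The same equality shows that
\begin{equation}\label{indexp}
 [A:V]=p \quad \Longrightarrow \quad [A:V]_t=\beta_n, \quad
 \text{where } n=\max\{\deg x \mid x \in A-V\}.
\end{equation}

\begin{definition}
The \emph{gradient} of a filtered group $A$ is
\[ \delta(A)=\inf\left\{\ \frac{\rk(V)}{[A:V]_t} \ \Big|\
   V \text{ is an open subgroup of } A\ \right\}. \]
\end{definition}

Finite filtered groups have gradient 0. We write $\langle R\rangle^A$
for the normal closure of $R$ in $A$.

\begin{proposition}\label{gradient}
Let $A$ be a filtered group.

(a) If $V \leq A$ is open, then $\delta(V) \geq [A:V]_t\,\delta(A)$.

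(b) If $A_0 \leq A$ is dense, or has finite index, then
$\delta(A_0) \geq \delta(A)$.

(c) If $R \subseteq A$ is finite or countable and $N$ is the closure
of $\langle R \rangle^A$, then
\[ \delta(A/N) \geq \delta(A)-w(R). \]
\end{proposition}
\begin{proof}
(a) This follows from the multiplicativity of the weighted index.

(b) Let $A_0$ be dense. Its open subgroups are the groups
$V \cap A_0$, with $V$ open in $A$. The group $V \cap A_0$ is dense in
$V$, so $[A_0:V \cap A_0]_t=[A:V]_t$ and
$\rk(V \cap A_0) \geq \rk(V)$. This proves the first claim. A subgroup
of finite index is dense in an open subgroup, so the second claim
follows from the first one and (a).

(c) Let $V$ be an open subgroup containing $N$. We claim that
$\langle R \rangle^A=\langle R' \rangle^V$ for a set $R'$ with
$w(R') \leq [A:V]_t\,w(R)$. There is a chain of subgroups from $A$ to
$V$ in which each term is normal of index $p$ in the previous one, so
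we may assume that $[A:V]=p$. Choose $x \in A-V$ of degree $n$ as
in~\eqref{indexp}. For $r \in R$, put $r_0=r$ and
$r_{j+1}=[r_j,x]=r_j^{-1}r_j^x$. Then
$r^{x^j} \in \langle r_0,\dots,r_j \rangle$ and
$w(r_j) \leq t^{jn}w(r)$. Since $A$ is the union of the cosets $x^jV$,
$0 \leq j<p$, the set $R'=\{r_j \mid r \in R,\ 0 \leq j<p\}$ has the
required properties.

Take a set that generates a dense subgroup of $V/N$, and lift it to a
set $Y \subseteq V$ of the same weight. The set $Y \cup R'$ normally
generates each of the finite $p$-groups $V/(V \cap D_n)$, and
therefore generates it. Thus
\[ \rk(V) \leq \rk(V/N)+[A:V]_t\,w(R). \]
It remains to divide by $[A:V]_t=[A/N:V/N]_t$.
\end{proof}

\begin{lemma}\label{jennings}
Let $V$ be an open subgroup of $F$ and let $M=\Fp[V \backslash F]$ be
the corresponding right permutation module. Then, as polynomials in
$t$,
\[ \sum_{n \geq 0} \dim(MI^n/MI^{n+1})\,t^n=[F:V]_t. \]
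\end{lemma}
\begin{proof}
Choose elements $z_i \in F$ that represent a homogeneous basis of
$\bigoplus_n D_n/D_{n+1}$, and order them in any way. By the theorem
of Jennings, Lazard and Quillen
(see~\cite{quillen} and~\cite[Chapter~12]{ddms}), the ordered products
$\prod_i (z_i-1)^{a_i}$ with $0 \leq a_i<p$ and
$\sum_i a_i\deg z_i=n$ represent a basis of $I^n/I^{n+1}$.

Make the choice in such a way that the list starts with elements of
$V$ representing a basis of $\bigoplus_n (V \cap D_n)/(V \cap D_{n+1})$.
There remain $c_n(F)-c_n(V)$ elements of degree $n$, and $k$ elements
in all, where $p^k=[F:V]$. Write $M=\Lambda/J$, where $J$ is the
closed right ideal generated by the elements $v-1$, $v \in V$. The
products that involve an element from the first part of the list lie
in $J$. Their closed span has codimension $p^k$, so it is equal to
$J$. The remaining products of degree $n$ therefore represent a basis
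of $MI^n/MI^{n+1}$, and counting them gives the formula.
\end{proof}

\begin{proposition}\label{positive}
Let $G$ be a Golod--Shafarevich pro-$p$ group, filtered as a quotient
of $F$, and let $t$ satisfy~\eqref{gs}. Then $\delta(G)>0$.
\end{proposition}
\begin{proof}
By Proposition~\ref{gradient}(c), it is enough to show that
$\delta(F) \geq dt-1$. Let $V$, $M$ and $J$ be as above and let $Y$
generate a dense subgroup of $V$. Put $J_n=J \cap I^n$ and, for
$n \geq 0$,
\[ m_n=\dim M/MI^{n+1}, \qquad
   j_n=\dim J/J_{n+1}=1+d+\dots+d^n-m_n. \]
Put also $m_{-1}=j_{-1}=0$. Let $e_n$ be the number of elements of $Y$
of degree at most $n$.

The map $v \mapsto v-1+JI$ is a continuous homomorphism from $V$ onto
the finite group $J/JI$. Hence the elements $y-1$, $y \in Y$, span
$J/JI$. Since $JI=Ju_1+\dots+Ju_d$ and $J_nu_i \subseteq J_{n+1}$,
\[ e_n \geq \dim J/(JI+J_{n+1}) \geq j_n-d\,j_{n-1}
   =1-m_n+d\,m_{n-1}. \]
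Multiply by $(1-t)t^n$ and sum over $n \geq 0$. By
Lemma~\ref{jennings}, the result is
$w(Y) \geq 1+(dt-1)[F:V]_t$.
\end{proof}


\section{Branching property}

\begin{theorem}\label{branch}
Let $G$ be a pro-$p$ group with a finitely generated dense subgroup
$\Gamma$. Assume that some open subgroup of $G$ maps continuously onto
a Golod--Shafarevich pro-$p$ group. Then there is a continuous
homomorphism $\rho:G \to \A(p)$ such that

(a) $\rho(\Gamma)$ is a just infinite branch $p$-group,

(b) $\rho(G)$ is a just infinite branch pro-$p$ group.

Moreover, uncountably many subgroups $\Gamma \cap \Ker(\rho)$ arise
from such homomorphisms.
\end{theorem}

\begin{corollary}\label{abstract}
Every abstract Golod--Shafarevich group has uncountably many pairwise
nonisomorphic quotients that are just infinite branch $p$-groups of
$p$-adic automorphisms.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{branch} to the image of the group in its pro-$p$
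completion, and note that a finitely generated group has only
countably many homomorphisms to a given countable group.
\end{proof}

The proof of Theorem~\ref{branch} is divided into several lemmas. In
the rest of the section, finite generation and finite index are meant
in the abstract sense.

\subsection{Two ways of imposing relations}

The first lemma finds relations that an open subgroup can absorb,
although their conjugates under the whole group destroy it.

\begin{lemma}\label{asymmetric}
Let $A$ be a finitely generated filtered group with $\delta(A)>0$.
There are an open normal subgroup $V$ of $A$ and a closed normal
subgroup $B$ of $V$ such that
\[ \delta(V/B)>0 \qquad\text{and}\qquad \langle B \rangle^A=V. \]
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_d$ generate $A$. We first show, by induction on $k$,
that a normal subgroup $N'$ of index $p^k$ in $A$ is the normal
closure of at most $d(k+1)$ elements. This is clear for $k=0$.
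Otherwise choose $N$ such that $N/N'$ is central of order $p$ in
$A/N'$, and let $y_1,\dots,y_\ell$ normally generate $N$, with
$\ell \leq dk$. We may assume that $y_1 \notin N'$ and, after
multiplying by powers of $y_1$, that $y_2,\dots,y_\ell \in N'$. The
$\ell+d$ elements
\[ y_2,\dots,y_\ell,\quad y_1^p,\quad [y_1,x_1],\dots,[y_1,x_d] \]
lie in $N'$. Modulo their normal closure, $N$ is generated by the
central element $y_1$ of order at most $p$. Hence this normal closure
is $N'$.

Write $c_i=c_i(A)$ and $s_n=\sum_{i<n}c_it^i$. The sequence $s_n$
tends to infinity. Otherwise
$\rk(D_n) \leq \sum_{i \geq n}c_it^i$ would tend to 0, contradicting
$\delta(A)>0$. By the first paragraph,
$D_n=\langle R_n \rangle^A$ for a set $R_n \subseteq D_n$ with
\[ w(R_n) \leq d\Bigl(1+\sum_{i<n}c_i\Bigr)t^n \leq d(1+s_n). \]
On the other hand, $\beta_i \geq 1+t^i \geq 2^{t^i}$, so
Proposition~\ref{gradient}(a) gives
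\[ \delta(D_n) \geq 2^{s_n}\delta(A). \]
Choose $n$ with $w(R_n)<\delta(D_n)$, let $V=D_n$, and let $B$ be the
closure of $\langle R_n \rangle^V$. Then $\delta(V/B)>0$ by
Proposition~\ref{gradient}(c).
\end{proof}

The second lemma removes a quotient of gradient 0.

\begin{lemma}\label{removal}
Let $A$ be a finitely generated filtered group with $\delta(A)>0$, and
let $N$ be a normal subgroup whose closure $\overline N$ satisfies
$\delta(A/\overline N)=0$. There are an open subgroup $V \geq N$ and a
closed normal subgroup $B$ of $V$ such that
\[ \delta(V/B)>0 \qquad\text{and}\qquad BN=V. \]
\end{lemma}
\begin{proof}
There is an open subgroup $V \geq \overline N$ with
\[ \rk(V/\overline N)<[A:V]_t\,\delta(A) \leq \delta(V). \]
Choose $Y \subseteq V$ such that $w(Y)<\delta(V)$ and
$\langle Y \rangle N$ is dense in $V$. Let $v_1,\dots,v_\ell$ generate
$V$. For every $n$ we can write $v_i=h_ie_i$, with
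$h_i \in \langle Y \rangle N$ and $e_i \in V \cap D_n$. If $n$ is
large, the set $Y'=Y \cup \{e_1,\dots,e_\ell\}$ still has weight
smaller than $\delta(V)$, and $\langle Y' \rangle N=V$. Let $B$ be the
closure of $\langle Y' \rangle^V$ and apply
Proposition~\ref{gradient}(c).
\end{proof}

\subsection{Locally normal subgroups}

A \emph{$p$-topology} on a group is a group topology in which the open
normal subgroups of $p$-power index form a base of neighborhoods of 1.
Subgroups and quotients inherit $p$-topologies.

\begin{definition}
Let $Q$ be a group with a $p$-topology. A \emph{chart} of $Q$ is a
continuous homomorphism $\theta:U \to A$ from an open subgroup $U$ of
$Q$ onto a filtered group $A$ with $\delta(A)>0$. The group $Q$ is
\emph{admissible} if it is a finitely generated $p$-group and has a
chart.
\end{definition}

By Proposition~\ref{gradient}(b), the restriction of a chart to a
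smaller open subgroup is a chart onto its image.

For the duration of this subsection $Q$ is an admissible group. We use
a variant of the structure lattice of Wilson~\cite{wilson:ji} and of
Caprace, Reid and Willis~\cite{caprace-r-w}. A subgroup of $Q$ is
\emph{locally normal} if its normalizer is open (it need not be
closed). Let $\Lat$ be the set of commensurability classes $[M]$ of
locally normal subgroups, where $[M] \leq [N]$ if $M \cap N$ has
finite index in $M$. The largest element is $\top=[Q]$. The group $Q$
acts on $\Lat$ by conjugation, with open stabilizers and hence with
finite orbits.

Any finitely many classes can be represented by normal subgroups of a
single open subgroup $U$. For such representatives,
\[ [M] \wedge [N]=[M \cap N], \qquad [M] \vee [N]=[MN] \]
are the greatest lower bound and the least upper bound. The first
claim is clear. For the second, let $[M],[N] \leq [E]$. Since
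$M \cap E$ and $N \cap E$ have finitely many conjugates, $E$ contains
subgroups $M_0 \leq M$ and $N_0 \leq N$ of finite index that are
normal in $U$. The group $MN/M_0N_0$ is a product of two finite normal
subgroups, so $[MN] \leq [E]$.

\begin{lemma}\label{meet}
If $a \vee b_1=a \vee b_2=\top$ in $\Lat$, then
$a \vee (b_1 \wedge b_2)=\top$.
\end{lemma}
\begin{proof}
Represent $a,b_1,b_2$ by normal subgroups $M,N_1,N_2$ of an open
subgroup. The group $H=MN_1 \cap MN_2$ has finite index in $Q$, and
\[ H' \leq [MN_1,MN_2] \leq M(N_1 \cap N_2). \]
Since $H$ is finitely generated and torsion, $H'$ has finite index.
\end{proof}

Call $a \in \Lat$ \emph{small} if $a \leq [\Ker(\theta)]$ for some
chart $\theta$. Conjugates of small classes are small, and so are all
classes below a small class. The class $\top$ is not small, because
the image of a chart is infinite.

\begin{lemma}\label{small}
(a) There is a small class $a$ with $\bigvee_{g \in Q}a^g=\top$.

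(b) If $a$ is small and $a \vee b$ is not, then there is a small class
$a' \geq a$ with $a' \vee b=\top$.
\end{lemma}
\begin{proof}
Since $Q$ is finitely generated, so is the image of every chart.

(a) Take a chart $\theta:U \to A$ and subgroups $V$ and $B$ as in
Lemma~\ref{asymmetric}. The induced map $\theta^{-1}(V) \to V/B$ is a
chart, so $a=[\theta^{-1}(B)]$ is small. The conjugates of
$\theta^{-1}(B)$ under $U$ are normal in the open subgroup
$\theta^{-1}(V)$, and their product is $\theta^{-1}(V)$.

(b) Take a chart $\theta:U \to A$ with $a \leq [\Ker(\theta)]$. After
shrinking $U$, we have $b=[E]$ for a normal subgroup $E$ of $U$. Put
$N=\theta(E)$. If $A/\overline N$ had positive gradient, then
$U \to A/\overline N$ would be a chart whose kernel contains
$\Ker(\theta)E$, and $a \vee b$ would be small. Therefore
Lemma~\ref{removal} applies and gives subgroups $V$ and $B$. The class
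$a'=[\theta^{-1}(B)]$ is small and $a' \geq a$. Both $\theta^{-1}(B)$
and $E$ are normal subgroups of $\theta^{-1}(V)$, and their product is
$\theta^{-1}(V)$.
\end{proof}

\subsection{Construction of the tree}

\begin{proposition}\label{split}
Let $Q$ be an admissible group. There are an open normal subgroup $L$
of index $p$ in $Q$, an admissible group $\tilde Q$, and a
homomorphism
\[ \psi:Q \to C_p \ltimes \tilde Q^X, \qquad
   \psi(g)=\pi_g\,(g_0,\dots,g_{p-1}), \]
with image of finite index, such that $L$ is the kernel of
$g \mapsto \pi_g$ and each map $g \mapsto g_x$ is a continuous
homomorphism from $L$ onto $\tilde Q$.
\end{proposition}
\begin{proof}
Let $a$ be as in Lemma~\ref{small}(a). There are finitely many joins
of nonempty sets of conjugates of $a$. Let $m$ be maximal among those
that are small. If $m$ were fixed by $Q$, it would lie above all
conjugates of $a$ and would be equal to $\top$. Hence the stabilizer
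of $m$ is a proper open subgroup of $Q$. It is contained in an open
normal subgroup $L$ of index $p$.

Let $g \in Q-L$. Then $m^g \neq m$ and, since the orbit of $m$ is
finite, $m^g \not\leq m$. By the maximality of $m$, the class
$m \vee m^g$ is not small, and neither is any class above it. Apply
Lemma~\ref{small}(b) successively, with $b$ running through the
finitely many classes $m^g$, $g \in Q-L$. We obtain a small class
$m' \geq m$ such that $m' \vee m^g=\top$ for all $g \in Q-L$.

Choose a chart $\theta:U \to A$, with $U \leq L$, whose kernel $N$
satisfies $[N] \geq m'$. Then $[N] \vee [N^g]=\top$ for $g \notin L$
and, after conjugation,
\begin{equation}\label{independent}
 [N^g] \vee [N^h]=\top \qquad \text{whenever } gL \neq hL.
\end{equation}
Let $C=\bigcap_{h \in L}N^h$ and $\tilde Q=L/C$. The group $\tilde Q$
is a finitely generated $p$-group, and $\theta$ induces a chart
$U/C \to A$. Thus $\tilde Q$ is admissible.

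Fix $s \in Q-L$. For $g \in Q$ and $x \in X$, define $\pi_g(x) \in X$
and $g_x \in \tilde Q$ by
\[ gs^xL=s^{\pi_g(x)}L, \qquad g_x=s^{-\pi_g(x)}gs^x\,C. \]
We have $\pi_g \in C_p$ and $(gh)_x=g_{\pi_h(x)}h_x$, so $\psi$ is a
homomorphism. The kernel of $g \mapsto \pi_g$ is $L$. On $L$, the map
$g \mapsto g_x=s^{-x}gs^xC$ is continuous and surjective, with kernel
$C^{(x)}=s^xCs^{-x}$.

Let $E^{(x)}=\bigcap_{y \neq x}C^{(y)}$. The group $C^{(x)}$ is the
intersection of the finitely many conjugates $N^g$ with
$g \in Ls^{-x}$, while $E^{(x)}$ is the intersection of the conjugates
$N^h$ with $h \notin Ls^{-x}$. By~\eqref{independent} and repeated use
of Lemma~\ref{meet}, first in $h$ and then in $g$, we get
$[C^{(x)}] \vee [E^{(x)}]=\top$. In other words, $C^{(x)}E^{(x)}$ has
finite index in $L$. Therefore $\psi(E^{(x)})$ is a subgroup of finite
index in the factor of $\tilde Q^X$ at the coordinate $x$. This holds
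for every $x$, so $\psi(Q)$ has finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{branch}]
Give $\Gamma$ the $p$-topology induced from $G$. By
Proposition~\ref{positive} and Proposition~\ref{gradient}(b), for a
suitable $t$ the group $\Gamma$ has a chart $\theta:U \to A$. We may
assume that $U$ is normal in $\Gamma$. Let $T$ be a transversal for
$U$ in $\Gamma$.

Let $N_1,N_2,\dots$ be any sequence of normal subgroups of infinite
index in $\Gamma$. We construct $\rho$ satisfying (a) and (b) such
that $\Gamma \cap \Ker(\rho)$ is different from every $N_i$. This
proves all the claims.

For every $n$, the group $\bigcap_{g \in \Gamma}\theta^{-1}(D_n)^g$
has finite index in $\Gamma$, so it is not contained in $N_i$. Thus we
can choose $r_i \in U-N_i$ such that the elements $\theta(r_i^g)$,
$g \in T$, $i \geq 1$, have total weight smaller than $\delta(A)/2$.
Next, as in~\cite{wilson:presentations}, enumerate the elements
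$a_1,a_2,\dots$ of $A$ and choose integers $k_j$ such that the
elements $a_j^{p^{k_j}}$ have total weight smaller than $\delta(A)/2$.
Let $A^*$ be the quotient of $A$ by the closed normal subgroup
generated by these two families. It is a $p$-group, and
$\delta(A^*)>0$ by Proposition~\ref{gradient}(c).

Let $C$ be the intersection of the $\Gamma$-conjugates of the kernel
of $U \to A^*$, and let $Q^{(0)}=\Gamma/C$. The subgroup $C$ contains
every $r_i$. The group $U/C$ embeds in a finite direct power of $A^*$,
so $Q^{(0)}$ is a $p$-group, and $U/C \to A^*$ is a chart. Thus
$Q^{(0)}$ is admissible.

Repeated application of Proposition~\ref{split} gives admissible
groups $Q^{(k)}$ and homomorphisms $\psi_k$ as in
Lemma~\ref{recursion}. The resulting homomorphism
$\rho:\Gamma \to Q^{(0)} \to \A(p)$ has as its image a finitely
generated branch $p$-group. The subgroups $L^{(k)}$ are open and the
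maps $g \mapsto g_x$ are continuous on them. By induction on $n$, the
kernel of the action of every $Q^{(k)}$ on $X^n$ is open. Hence $\rho$
is continuous and extends to $G$, and $\rho(G)$ is the closure of
$\rho(\Gamma)$. Now (a) and (b) follow from Lemma~\ref{ji}. Finally,
$r_i \in \Ker(\rho)-N_i$ for every $i$.
\end{proof}


\section{Hausdorff dimension}

By~\cite{barnea-s}, the Hausdorff dimension of a closed subgroup $P$
of $\A(p)$, with respect to the metric given by the level stabilizers,
is
\[ \dimh(P)=\liminf_{n \to \infty}\frac{p-1}{p^n-1}\,\log_p[P:P_n]. \]

\begin{theorem}\label{dimension}
Every Golod--Shafarevich pro-$p$ group has a Golod--Shafarevich
quotient $G$ such that $\dimh(\rho(G))=0$ for every continuous
homomorphism $\rho:G \to \A(p)$ with spherically transitive image.
\end{theorem}

The theorem is a consequence of the following two lemmas. The second
one is close in spirit to the bounds of Ab\'ert and Vir\'ag for
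solvable groups~\cite{abert-v}.

\begin{lemma}\label{counting}
Let $R \subseteq F$ and $t$ satisfy~\eqref{gs}. There are a set
$R^* \supseteq R$ that satisfies~\eqref{gs} and positive integers $c$
and $\nu$ such that, for $n \geq \nu$, every continuous homomorphism
$F \to W_n$ that is trivial on $R^*$ is trivial on $D_{cn}$.
\end{lemma}
\begin{proof}
Choose $c$ with $pt^c<1$. There are at most $p^{dp^n}$ continuous
homomorphisms $F \to W_n$. If one of them is nontrivial on $D_{cn}$,
then a Haar random element of $D_{cn}$ lies in its kernel with
probability at most $1/p$. Hence there is a set $R_n$ of $dp^n+1$
nontrivial elements of $D_{cn}$ that is not contained in the kernel of
any such homomorphism. The series $\sum_n (dp^n+1)t^{cn}$ converges,
so $R^*=R \cup \bigcup_{n \geq \nu}R_n$ satisfies~\eqref{gs} for large
$\nu$.
\end{proof}

\begin{lemma}\label{depth}
Let $\rho:F \to \A(p)$ be a continuous homomorphism with spherically
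transitive image $P$. If there is a constant $c$ such that $D_{cn}$
acts trivially on $X^n$ for all large $n$, then $\dimh(P)=0$.
\end{lemma}
\begin{proof}
Let $V_k$ be the stabilizer in $F$ of the vertex $0^k$. By
transitivity, $[V_k:V_{k+1}]=p$. Let $n_k$ be the largest degree of an
element of $V_k-V_{k+1}$. By assumption, $n_k<c(k+1) \leq 2ck$ for
large $k$. By~\eqref{indexp},
$[F:V_k]_t=\beta_{n_0}\cdots\beta_{n_{k-1}}$.

The group $E_k=P_k/P_{k+1}$ is a submodule of the $F$-module of
functions $X^k \to \Fp$, which is the dual of
$M=\Fp[V_k \backslash F]$. Suppose that $g \in F$ acts trivially on
$X^k$ and that $\deg g>n_k$. All conjugates of $g$ have the same two
properties, so they lie in $V_{k+1}$, and $g$ acts trivially on
$X^{k+1}$. This applies to every iterated commutator of an element of
$\rho^{-1}(P_k)$ with $n_k$ elements of $F$. Therefore $I^{n_k}$
annihilates $E_k$, and $\dim E_k \leq \dim M/MI^{n_k}$. Let
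$a_0,a_1,\dots$ be independent random variables, uniformly distributed
in $\{0,\dots,p-1\}$. By Lemma~\ref{jennings},
\begin{equation}\label{probability}
 \frac{\dim E_k}{p^k} \leq
 \mathrm{Prob}\Bigl(\ \sum_{i<k}a_in_i<n_k\ \Bigr).
\end{equation}

Assume that $\dimh(P)>0$. Then there is $\eta>0$ such that
$\sum_{k<n}\dim E_k \geq \eta p^n$ for all large $n$. Choose $\ell$
with $p^{-\ell} \leq \eta/2$, and call $k$ good if
$\dim E_k \geq \eta p^k/(2\ell)$. Since $\dim E_k \leq p^k$, the
indices $k<n-\ell$ contribute at most $\eta p^n/2$ to the sum. Thus,
for large $n$, the interval $[n-\ell,n)$ contains a good index.

By the law of large numbers, $\sum_{i<k}a_in_i \geq \sum_{i<k}a_i \geq k/4$
with probability tending to 1. Hence~\eqref{probability} shows that
$n_k \geq k/4$ for all large good $k$. Now let $k$ be large and
consider the good indices $i$ in $[k/2,k)$. Their number tends to
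infinity with $k$, and each of them has $n_i \geq k/8$. Since
$n_k<2ck$, the event in~\eqref{probability} requires $a_i=0$ for all
but at most $16c$ of these indices. Its probability therefore tends to
0, contradicting the existence of infinitely many good indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dimension}]
Let $G$ be the group defined by the relators $R^*$ from
Lemma~\ref{counting}, and apply Lemma~\ref{depth} to the composition
$F \to G \to \A(p)$.
\end{proof}

Infinite finitely constrained groups of $p$-adic automorphisms have
positive dimension~\cite[Theorem~4]{sunic}. Thus none of the branch
quotients of the group $G$ in Theorem~\ref{dimension} is finitely
constrained.


\section{Galois groups and further properties}

Call a Galois extension of a number field a \emph{branch
$p$-extension} if its group is isomorphic to a closed, just infinite,
branch subgroup of $\A(p)$.

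\begin{theorem}\label{galois}
Let $K$ be a number field with $u$ infinite places and let $p$ be a
prime.

(a) If the $p$-rank of the class group of $K$ is greater than
$2+2\sqrt{u+1}$, then $K$ has uncountably many everywhere unramified
branch $p$-extensions. For example, this holds for
$K=\Q(\sqrt{-30030})$ and $p=2$.

(b) If $S$ is a finite set of more than $u+2+2\sqrt{u+1}$ primes of
$K$ whose norms are congruent to 1 modulo $p$, then $K$ has
uncountably many branch $p$-extensions that are tamely ramified and
unramified outside $S$. Such sets $S$ exist for every $K$ and $p$.

(c) More generally, $G_{K,S}$ has uncountably many just infinite
branch quotients whenever it has an open Golod--Shafarevich subgroup.
\end{theorem}
\begin{proof}
The group $G_{K,S}$ is topologically finitely generated, so (c) is a
special case of Theorem~\ref{branch}. Parts (a) and (b) follow from
(c) and Example~\ref{tame}. The field $\Q(\sqrt{-30030})$ has $u=1$
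and six ramified primes, so by genus theory its class group has 2-rank
$5>2+2\sqrt2$. In (b), a pro-$p$ extension that is unramified at the
primes over $p$ is tame, and there are infinitely many primes of $K$
over rational primes congruent to 1 modulo $p$.
\end{proof}

We end with a comparison to the explicit examples. The groups
$G_{p,f}$ from~\cite{sunic} are amenable, while the branch quotients
in Corollary~\ref{abstract} need not be. Ershov~\cite{ershov:T}
constructed, for every sufficiently large $p$, an abstract
Golod--Shafarevich group with Kazhdan's property (T). Its just
infinite branch quotients are infinite $p$-groups with property (T),
and hence are not amenable.


\end{document}
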